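\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\title{Well-quasi-ordering group-labelled graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove the graph minor theorem for group-labelled graphs: for every finite group $\Gamma$, abelian or not, every infinite sequence of $\Gamma$-labelled graphs has a term that is a minor of a later term. It follows that graphs are well-quasi-ordered by odd minors, and that the frame matroids over any finite group are well-quasi-ordered by minors.
\end{abstract}

\section{Introduction}

The graph minor theorem of Robertson and Seymour \cite{RS20} states that in every infinite sequence of graphs, some graph is a minor of a later one. Contraction changes the lengths of cycles, so the theorem says nothing about properties such as having no $k$ disjoint odd cycles. Group-labelled graphs are the usual way to retain this kind of information.

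Let $\Gamma$ be a group. A \emph{$\Gamma$-labelled graph} is a graph in which the two orientations of each edge carry mutually inverse elements of $\Gamma$. \emph{Shifting} by a function $\sigma:V(G)\to\Gamma$ replaces the label $g$ of each edge oriented from $u$ to $v$ by $\sigma(u)g\sigma(v)^{-1}$. A \emph{minor} is obtained by shifting, deleting vertices and edges, and contracting non-loop edges labelled $1$.

Much of graph minor theory has been extended to labelled graphs. Geelen and Gerards \cite{GG} described the structure around a large clique minor when $\Gamma$ is finite and abelian. Huynh, Joos, and Wollan \cite{HJW} refined the flat wall theorem. Thomas and Yoo \cite{TY} did so in the undirected model, where both orientations of an edge have the same label, and this line of work led to the classification of Erd\H{o}s-P\'osa properties in \cite{GHKOY}. Huynh \cite{Huy} and Liu and Yoo \cite{LY} solved the disjoint paths problem over finite abelian groups in the two models. McCarty, McFarland, and Wollan \cite{MMW} gave a structure theorem for immersions over arbitrary finite groups.

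Well-quasi-ordering for finite \emph{abelian} groups was announced by Geelen, Gerards, and Whittle as part of their matroid minors project (see \cite{GGW}). To our knowledge no proof has appeared, and the nonabelian case has been open. We prove the general statement.

\begin{theorem}\label{main}
Let $\Gamma$ be a finite group. For every infinite sequence $G_1,G_2,\dots$ of $\Gamma$-labelled graphs, there exist $i<j$ such that $G_i$ is isomorphic to a minor of $G_j$.
\end{theorem}

This fails for every infinite group \cite{DFP}. For the undirected model of \cite{TY}, the theorem applies when every nonidentity element has order two, since the two models then coincide.

A graph $H$ is an \emph{odd minor} of $G$ if it is a minor of $G$ when all edges of both graphs carry the nonidentity element of $\mathbb Z/2\mathbb Z$. Minors of a labelled graph give minors of its frame matroid and its lift matroid \cite{Zas}. Over a finite abelian group, one can test for a fixed minor in polynomial time \cite{Huy}. Theorem \ref{main} therefore has the following consequences.

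\begin{cor}
\begin{enumerate}
\item[(a)] Graphs are well-quasi-ordered by odd minors.
\item[(b)] For every finite group $\Gamma$, the frame matroids and the lift matroids of $\Gamma$-labelled graphs are well-quasi-ordered by minors.
\item[(c)] For every finite group $\Gamma$, each minor-closed class of $\Gamma$-labelled graphs has finitely many excluded minors. If $\Gamma$ is abelian, the class can be recognized in polynomial time.
\end{enumerate}
\end{cor}

When $\Gamma$ is not cyclic, the frame matroids in (b) include matroids that are representable over no field.

From graph minor theory we use the grid theorem, the local structure theorem, and the routing theorem for surfaces. We do not use the graph minor theorem itself. Our induction on surfaces follows the plan of \cite{RS19}, and the idea of linking a vortex comes from \cite{RS17,DKMW}. Two ingredients are different. The tree-decompositions of \cite{RS18} are replaced by a short uncrossing argument that is insensitive to labels. We also need to correct the weights of paths routed in a surface. In an abelian group it is enough to pass suitable faces on one side or the other. In a nonabelian group the effect of a face is conjugated by the route taken to reach it, and the resulting elements may generate too small a subgroup. We resolve this in section \ref{sec:switch}.

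Section \ref{sec:prelim} collects the results we quote. Section \ref{sec:main} states two technical theorems, derives Theorem \ref{main}, and outlines the proofs. Section \ref{sec:bad} treats bad sequences in general. Sections \ref{sec:paint}--\ref{sec:surf} prove the theorem for surfaces, and sections \ref{sec:clique}--\ref{sec:end} reduce the general case to it.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and may have loops and parallel edges. The finite group $\Gamma$ is fixed throughout.

\subsection{Group-labelled graphs}

The \emph{weight} of a walk is the ordered product of its labels. A subgraph is \emph{null} if all its labels are $1$. The \emph{group} of a connected graph consists of the weights of the closed walks at a vertex; it is defined up to conjugacy.

\begin{lemma}\label{ears}
If $G$ is $2$-connected and $a\in V(G)$, then the group of $G$ at $a$ is generated by the weights of the cycles starting at $a$.
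\end{lemma}
\begin{proof}
Let $\Delta$ be the subgroup they generate. Build $G$ by ears from a cycle through $a$, shifting at the new vertices of each ear so that all its edges but one are null. By Menger's theorem each ear lies on a cycle through $a$ in the graph built so far. By induction, its remaining label is in $\Delta$.
\end{proof}

\begin{theorem}[Pap \cite{Pap}; see Theorem 3.1 in \cite{MMW}]\label{pap}
Let $\Delta\le\Gamma$, let $G$ be $\Gamma$-labelled, and let $A\subseteq V(G)$. For every $r\ge1$, there are $r$ disjoint paths with both ends in $A$ and weights outside $\Delta$, or at most $2r-2$ vertices meet all such paths.
\end{theorem}

A \emph{rooted graph} is a $\Gamma$-labelled graph with a finite sequence of vertices, not necessarily distinct, called \emph{roots}. For rooted graphs with equally many roots, write $H\le G$ if the following holds after a shifting of $G$ that is $1$ at the roots. There are disjoint connected null subgraphs $G_v$, for $v\in V(H)$, called \emph{branch sets}. The edges $uv$ of $H$ are represented by distinct further edges from $G_u$ to $G_v$ with the same labels. If $v$ is the $i$-th root of $H$, then $G_v$ contains the $i$-th root of $G$. Without roots, this is the minor relation. A \emph{variant} of a rooted graph is obtained by permuting its roots and shifting.

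\subsection{Well-quasi-orders}

A sequence $G_1,G_2,\dots$ is \emph{bad} if there are no $i<j$ with $G_i\le G_j$. A set $Q$ is \emph{wqo} if it contains no infinite bad sequence. In that case let $o(Q)$ be the ordinal height of its tree of finite bad sequences. If $Q'\subseteq Q$, then $o(Q')\le o(Q)$. The inequality is strict if some $\omega\in Q$ lies below no member of $Q'$.

\begin{lemma}\label{glue}
Let $Q$ be a wqo set of rooted graphs and let $k\in\mathbb N$. The following sets are wqo.
\begin{enumerate}
\item[(a)] The variants of members of $Q$.
\item[(b)] The graphs obtained from at most $k$ disjoint members of $Q$ by identifying roots and selecting at most $k$ of the roots.
\item[(c)] The \emph{chains} $G_1\cup\dots\cup G_n$ of any length, rooted at $(z,x_0,x_n)$. Here $z$ and the $x_i$ are tuples, possibly empty, and the graphs $G_i\in Q$ are glued along their roots $(z,x_{i-1},x_i)$. Each $G_i-z$ is required to have disjoint null paths, possibly trivial, joining corresponding entries of $x_{i-1}$ and $x_i$.
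\end{enumerate}
\end{lemma}
\begin{proof}
For (a) and (b), pass to a subsequence on which the operation is constant, and use that finite products of wqo sets are wqo. For (c), apply Higman's lemma \cite{Hig} and contract the null paths in the skipped terms.
\end{proof}

\subsection{Walls and surfaces}

Walls, tangles, and $K_t$-models are defined as in \cite{TY}.

\begin{theorem}[(2.3) in \cite{RST}]\label{grid}
For every $r$, every tangle of sufficiently large order has a truncation that is induced by an $r$-wall.
\end{theorem}

Surfaces are compact and connected, their boundary components are \emph{cuffs}, and genus means Euler genus. A \emph{collar} of a cuff is an annulus bounded by that cuff and disjoint from the other cuffs. We use three standard facts freely: the duality between disjoint paths and separating curves; a large wall in a fixed surface has a large subwall in a disc; and many disjoint essential arcs in a fixed surface include many parallel ones.

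An \emph{$\alpha$-near-embedding} of a graph writes it as an edge-disjoint union of \emph{cells} and \emph{vortices}. These share only vertices called \emph{nodes}, which are points of a surface with genus at most $\alpha$ and at most $\alpha$ cuffs. Each cell has at most three nodes and is represented by a disc with these nodes on its boundary. The discs meet each other and the cuffs only in nodes. There is one vortex for each cuff. It contains the nodes $v_1,\dots,v_n$ of the cuff, listed in order, and has a path-decomposition $(X_1,\dots,X_n)$ with $v_i\in X_i$ and $|X_i\cap X_{i+1}|\le\alpha$. A wall is \emph{flat} if it avoids the vortices and its routes through the cells form a wall drawn in a disc.

\begin{theorem}[\cite{RS16}, in the form given in \cite{KTW}; see also \cite{DKMW}]\label{structure}
For every $t$ there is $\alpha$ such that for every $r$ and every sufficiently large wall $W$ in a graph $G$, one of the following holds.
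\begin{enumerate}
\item[(1)] There is a $K_t$-model such that no separation of order less than $t$ has a branch set strictly on the side that is small for $W$.
\item[(2)] After at most $\alpha$ vertices are deleted, $G$ has an $\alpha$-near-embedding in which an $r$-subwall of $W$ is flat.
\end{enumerate}
\end{theorem}

For a graph drawn in a surface, a \emph{net} is a connected finite union of curves that meets the graph only in vertices. Its \emph{length} is the number of vertices on it. Two forests are \emph{homotopic} if they join the same pairs of boundary points, by homotopic paths. We need the following form of the main theorem of \cite{RS7}.

\begin{theorem}[\cite{RS7}]\label{route}
For every surface $\Sigma$ with at least three cuffs and every $z$, there is $w$ with the following property. Let $G$ be drawn in $\Sigma$, meeting the boundary in a set $T$ of at most $z$ vertices. Suppose that every net of length less than $w$ lies in a collar. Suppose also that, for each cuff $C$, every closed curve that is a net and is homotopic to $C$ has length at least $|T\cap C|$. Then for every forest $F$ in $\Sigma$ meeting the boundary in $T$, there is a homeomorphism $h$, fixing the boundary pointwise, such that $G$ contains a forest homotopic to $h(F)$.
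\end{theorem}

\section{Main theorem}\label{sec:main}

An \emph{assembly} is a rooted graph written as an edge-disjoint union of subgraphs called \emph{cells}. Some roots are called \emph{apices}, and some other vertices are called \emph{nodes}. Each cell contains all apices, between one and three nodes, and a specified tree that avoids the apices and whose leaves are these nodes. The \emph{skeleton} is the graph on the nodes with one edge for each pair of nodes in each cell, labelled by the weight of the path in the tree. Paths and cycles of the skeleton are taken to use at most one edge from each cell. Disjoint trees of the skeleton give disjoint trees of the graph, with the same weights.

Let $\Delta\le\Gamma$, and let $J$ be a set of rooted graphs closed under shifting the first root by elements of $\Delta$. An assembly is \emph{$(\Delta,J)$-plain} if its roots and the vertices shared by cells are all nodes or apices, and each cell is of one of two kinds:
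\begin{itemize}
\item a single edge between two nodes, with label in $\Delta$, together with the apices; or
\item a member of $J$, rooted at its only node and the apices.
\end{itemize}

\begin{theorem}\label{plain}
If $J$ is wqo, then for every $k$ the $(\Delta,J)$-plain assemblies with at most $k$ roots are wqo.
\end{theorem}

Theorem \ref{main} is the case in which $\Delta=\Gamma$, $k=0$, and $J$ consists of the one-vertex graphs with at most one loop.

We also need assemblies drawn on surfaces. Let $\Sigma$ have nonempty boundary, and fix finitely many disjoint directed closed arcs in the boundary, called \emph{sides}. The closures of the remaining arcs and cuffs are \emph{corners}. Fix a base point with a local orientation, and subgroups $N\trianglelefteq\Gamma_0\le\Gamma$. A \emph{painting} is an assembly with the following structure.
\begin{enumerate}
\item[(P1)] Nodes are points of $\Sigma$. Cells are represented by discs with their nodes on the boundary, and these discs meet only in nodes. Each side is divided by nodes into arcs, each lying on the boundary of its own \emph{border cell}. The other cells are \emph{interior}. Apart from these arcs, cells meet the boundary of $\Sigma$ only in nodes.
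\item[(P2)] For a side with border cells $c_1,\dots,c_n$, there are tuples $x_0,\dots,x_n$ such that $c_i$ has disjoint null paths, possibly trivial, from $x_{i-1}$ to $x_i$. They concatenate to paths called \emph{strands}. Strands are disjoint from each other, the apices, and the trees of the cells. Cells share only nodes, apices, and the entries of these tuples. The roots are the apices, the nodes on corners, and the ends of the strands.
\item[(P3)] The skeleton has its labels in $\Gamma_0$, and its path along each side is null. Modulo $N$, its labels are the values of a homomorphism $\varphi$ from the fundamental groupoid of $\Sigma$ to $\Gamma_0/N$.
\end{enumerate}

We turn cells into rooted graphs called \emph{readings}. The reading of $c_i$ is rooted at its two nodes on the side, its third node if any, the apices, $x_{i-1}$, and $x_i$. The third node is shifted so that the skeleton edges of the cell are null. For an interior cell, take any path $\beta$ in $\Sigma$ from the base point to a node $v$ of the cell. List the nodes starting at $v$, following the orientation transported along $\beta$, and then list the apices. Shift $v$ by any element of the coset $\varphi(\beta)$, and shift the other nodes so that the skeleton edges of the cell are null. The result is a reading \emph{along $\beta$}.

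A \emph{scheme} specifies $\Sigma$, its sides, $\Gamma_0$, $N$, a wqo set $J$, and a wqo set $W^s$ for each side $s$. A painting \emph{fits} the scheme if all readings of interior cells are in $J$ and all readings on $s$ are in $W^s$. A subscript $m$ selects the readings with $m$ nodes. The \emph{rank} of a scheme is
\[
\bigl(|N|,\ o(J_3),\ o(J_2),\ o(J_1),\ \text{genus},\ \text{number of cuffs},\ \{(o(W_3^s),o(W_2^s))\}_s\bigr).
\]
Tuples are compared lexicographically, and the last entry is compared in the multiset order. Thus ranks are well-ordered, and replacing a side by finitely many smaller ones lowers the rank.

\begin{theorem}\label{surface}
For every scheme and every $k$, the paintings that fit the scheme and have at most $k$ roots are wqo.
\end{theorem}

The two theorems are proved in the same way. From a bad sequence we obtain bad sequences of highly connected pieces, whose suitably linked small parts are wqo. If everything needed to build the first graph is plentiful around these pieces, we construct it as a minor of a later graph. Otherwise something is confined to a few places. We absorb those places into small parts, and what remains is covered by induction.

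\section{Bad sequences}\label{sec:bad}

In this section every assembly is plain or a painting. A \emph{piece} is a set $C$ of cells. Its \emph{boundary} $\partial C$ consists of its nodes that are roots or belong to a cell outside $C$. Its \emph{order} is $\lambda(C)=|\partial C|$. We view $C$ as a graph rooted at $\partial C$, the apices, and the tuples $x_i$ at the ends of its intervals of border cells. Pieces of bounded order have boundedly many roots. Counting nodes gives
\begin{equation}\label{submod}
\lambda(C\cap E)+\lambda(C\cup E)\le\lambda(C)+\lambda(E),\qquad
\lambda(C\setminus E)+\lambda(E\setminus C)\le\lambda(C)+\lambda(E).
\end{equation}

The \emph{bridges} of $C$ are the classes of cells connected through nodes outside $\partial C$, and $C$ is \emph{connected} if it has one bridge. It is \emph{well-linked} if it has no partition into two pieces of smaller order. For well-linked $C$, one of $C\cap E$ and $C\setminus E$ has order at least $\lambda(C)$. Hence, for every piece $E$,
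\begin{equation}\label{uncross}
\lambda(E\cup C)\le\lambda(E)\quad\text{or}\quad\lambda(E\setminus C)\le\lambda(E).
\end{equation}
A piece $C\subseteq B$ is \emph{tight in $B$} if $\lambda(E)\ge\lambda(C)$ whenever $C\subseteq E\subseteq B$. By Menger's theorem, this means that $\partial C$ is joined to $\partial B$ by $\lambda(C)$ disjoint paths through cells of $B\setminus C$. In particular, tightness is transitive. A \emph{core} of $B$ is a connected, well-linked, tight piece of $B$. A piece is \emph{open} if each of its boundary nodes is joined to a root node by a path through cells outside the piece.

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] If $C\subseteq B$ is well-linked, then every piece of minimum order between $C$ and $B$ is tight and well-linked. If $C$ is also connected, then an inclusion-minimal such piece is a core.
\item[(b)] A tight piece that is not well-linked has a partition into two tight pieces of smaller order.
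\item[(c)] If the cores of order at most $k$ of a family of pieces are wqo, then so are their tight pieces of order at most $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Such a piece $E$ is tight. Suppose it splits into $E_1,E_2$ of smaller order. We may assume $\lambda(C\cap E_1)\ge\lambda(C)$, and then $\lambda(C\cup E_1)\le\lambda(E_1)<\lambda(E)$, a contradiction. If $C$ is connected, it lies in a bridge of $E$, and this bridge has order at most $\lambda(E)$.

(b) Split $C$ into $C_1,C_2$ of smaller order, minimizing the sum of their orders. If $C_1\subseteq E\subseteq C$ and $\lambda(E)<\lambda(C_1)$, then \eqref{submod} gives $\lambda(C_2\setminus E)<\lambda(C_2)$, a contradiction. So $C_1$, and likewise $C_2$, is tight.

(c) Bridges of tight pieces are tight, and only boundedly many of them contain border cells. Apply (b), Lemma \ref{glue}, and induction on the order.
\end{proof}

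\begin{lemma}\label{bad}
Take a bad sequence of assemblies with boundedly many roots, whose cells are wqo and in which every component of the skeleton contains a root. Assume:
\begin{enumerate}
\item[$(*)$] For each order there is a wqo set such that, whenever $B$ is a connected open piece and $C$ is a core of $B$, both of that order, either $C$ is in this set or a variant of $C$ is a minor of $B$.
\end{enumerate}
Then there is a bad sequence $A_1,A_2,\dots$ of cores of these assemblies, of a common order $k$, with the following property. For arbitrarily large $K$, there is a bad sequence $B_1,B_2,\dots$ of open pieces of distinct terms $A_i$ such that
\begin{enumerate}
\item[(i)] each $B_j$ is well-linked of order $K$;
\item[(ii)] the proper tight pieces of the $B_j$ are wqo;
\item[(iii)] every piece between $B_j$ and the corresponding $A_i$ has order at least $k$.
\end{enumerate}
\end{lemma}
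\begin{proof}
We allow all variants of pieces. By Lemma \ref{basic}(c), there is a least $k$ for which the cores of order $k$ are not wqo. Following Nash-Williams \cite{NW}, choose a bad sequence $A_1,A_2,\dots$ of them, successively minimizing the number of cells.

The proper cores of the $A_i$ are wqo. For orders below $k$ this is the choice of $k$. Suppose that $C_1,C_2,\dots$ is a bad sequence of proper cores of order $k$, with $C_j\subset A_{n_j}$. By $(*)$, after taking variants and a subsequence, $C_j\le A_{n_j}$ and the $n_j$ increase. Then $A_1,\dots,A_{n_1-1},C_1,C_2,\dots$ is bad, contrary to minimality. As in Lemma \ref{basic}(c), all proper tight pieces are therefore wqo.

For each $A=A_i$, pick a cell $e$ containing a node of $\partial A$. Let $D$ be a maximal proper core of $A$ containing $e$, or let $D=\{e\}$ if there is none. Then $A\setminus D$ is open. We claim that
\begin{equation}\label{key}
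\lambda(E)\ge\min\{\lambda(C),k\}\quad\text{whenever $C$ is a core of $A\setminus D$ and $C\subseteq E\subseteq A$.}
\end{equation}
Otherwise take a counterexample $E$ of minimum order that is a core. Tightness of $C$ gives $\lambda(E\setminus D)\ge\lambda(C)>\lambda(E)$. So $E$ meets $D$, and \eqref{uncross} gives $\lambda(E\cup D)\le\lambda(E)<k$. By Lemma \ref{basic}(a), $E\cup D$ is a proper core strictly containing $D$, a contradiction.

The pieces $D$ are wqo, so the pieces $A\setminus D$ are not. By \eqref{key}, their cores of order at most $k$ are proper cores of the $A_i$, and hence are wqo. We can therefore repeat the argument on the pieces $A\setminus D$, obtaining a bad sequence of larger order, and continue indefinitely. Each sequence satisfies (i) and (ii). At the first repetition (iii) is \eqref{key}. If $B'\subseteq B$ come from consecutive later repetitions and $B'\subseteq E\subseteq A$, then \eqref{key} and induction give
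\[
\lambda(E)\ge\lambda(E\cap B)+\lambda(E\cup B)-\lambda(B)\ge k.\qedhere
\]
\end{proof}

Let $B$ be well-linked of order $K$, and split it into two pieces that share $\mu<K/4$ nodes. One piece has order at least $K$, so the other has order at most $2\mu$. We call them \emph{large} and \emph{small}. This defines a tangle in the skeleton of $B$, of order tending to infinity with $K$. For $B\subseteq A$ as in the lemma, a piece $E\subseteq A$ is called large or small according to $E\cap B$. By \eqref{submod} and (iii),
\begin{equation}\label{linked}
\text{every large piece of $A$ has order at least $k$.}
\end{equation}

The pieces we meet later are linked to a bounded set of auxiliary nodes, rather than to the roots. The next lemma makes them tight.

\begin{lemma}\label{repair}
For every $\theta$ there is $\theta'$ such that the following holds. Let $Y$ be a set of at most $\theta$ nodes of a piece $B$. Let $\mathcal P$ be a family of disjoint pieces of $B$ that are tight and have order at most $\theta$ when $Y$ is added to the roots. Then $B$ has a tight piece $X$ of order at most $\theta'$ such that each $P\setminus X$, for $P\in\mathcal P$, is a union of at most $\theta'$ disjoint tight pieces. Moreover, each component of $X$ contains a cell of a member of $\mathcal P$.
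\end{lemma}
\begin{proof}
Add $Y$ to the roots and use Lemma \ref{basic}(b) to split each $P$ into at most $2^\theta$ tight well-linked \emph{atoms}. Now return to the original roots. A node is \emph{inner} to a piece if it belongs to the piece but not to its boundary. For $y\in Y$, let $D_y$ be a maximal tight well-linked piece of order less than $\theta$ to which $y$ is inner, if one exists.

Let $C$ be an atom that has no inner node in $Y$ and is not tight. It is still well-linked. We show that it lies in some $D_y$. Choose $E\supseteq C$ of minimum order, and inclusion-minimal subject to that. Some $y\in Y$ is inner to $E$; write $D=D_y$. If $\lambda(E\cup D)\le\lambda(E)$ or $\lambda(C\cup D)\le\lambda(D)$, then Lemma \ref{basic}(a) and maximality give $C\subseteq D$. Otherwise $\lambda(E\setminus D)\le\lambda(E)$ and $\lambda(C\setminus D)\ge\lambda(C)$. By \eqref{submod}, $\lambda(C\cup(E\setminus D))\le\lambda(E)$. Minimality gives $E\cap D\subseteq C$, so $y$ is inner to $C$, a contradiction.

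At most $\theta$ atoms have an inner node in $Y$. These atoms and the non-tight ones therefore lie in a piece of order at most $2\theta^2$. Let $X$ be a piece of minimum order containing them. By \eqref{uncross}, we may add or remove each other atom, so that $X$ splits no atom. Finally, discard the components of $X$ that meet no atom.
\end{proof}

\section{Paintings}\label{sec:paint}

\subsection{Cutting and regrouping}

When we cut a surface, we duplicate the nodes on the cut and the tuples $x_i$ at the places where a side is cut. The copies become roots. In each resulting surface we choose a base point, transport the orientation to it along a path, and normalize $\varphi$ to be $1$ on that path. This creates no new readings.

\begin{lemma}\label{cut}
Let $B$ be an open piece of bounded order in a painting in which every component of the skeleton contains a root. Then $B$ is obtained by identifying roots of boundedly many paintings, whose schemes come from a finite list and have no larger rank. If $B$ is connected, one painting suffices, and either its rank is smaller or $B$ contains exactly one interval of each side. A core whose rank does not drop is itself a painting of the original scheme.
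\end{lemma}
\begin{proof}
Join $\partial B$ to the corners by a forest drawn through cells outside $B$. Erase those cells and cut along the forest, one arc at a time, each arc starting on a current corner. An arc ending in the interior changes nothing. An essential arc lowers the genus or, at equal genus, the number of cuffs. An inessential arc gives two surfaces, neither topologically more complicated than before. Since it starts on a corner, neither surface contains two intervals of one side.

Turn the sides whose cells were erased into parts of corners, and discard surfaces with no cell of $B$. Each remaining surface contains one of the boundedly many copies of nodes of $\partial B$. For a core, use disjoint paths as the forest. Then a node of $B$ is duplicated within $B$ only if an essential arc is cut.
\end{proof}

If arcs may also start on one specified side, the same argument shows that, unless the topology becomes simpler, only that side can be repeated.

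An \emph{$\ell$-repainting} of an assembly $A$ is a partition of its cells into \emph{parts}, together with a set $Y$ of at most $\ell$ nodes, satisfying the following conditions.
\begin{itemize}
\item At most $\ell$ parts are \emph{exceptional}. The others are, after shifting, the cells of a painting with at most $\ell$ roots and with genus and number of cuffs at most $\ell$. This painting meets the exceptional parts only in its roots.
\item Each part is a union of at most two pieces. Each of these is a cell of $A$, or shares at most $\ell$ nodes with the rest of $A$ and has these nodes joined to $Y$ by disjoint paths outside it.
\end{itemize}
The root nodes of $A$ play no role in this definition. A part that is a single cell of $A$ is \emph{old}.

\begin{lemma}\label{restrict}
Let $B_j$ be a sequence as in Lemma \ref{bad}, with $K$ sufficiently large in terms of $\ell$. Suppose that each $B_j$ is a piece of an assembly with an $\ell$-repainting whose parts are small. Then each $B_j$ is glued from a member of a fixed wqo set and a painting with boundedly many roots and cuffs. The cells of these paintings are wqo. Each is contained in a cell of the repainting of the same kind, with the same nodes, and $\varphi$ is inherited.
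\end{lemma}
\begin{proof}
Write $B=B_j$. Intersect with $B$ the pieces in the definition of a repainting, other than single cells. The intersections are small, and are tight when $Y$ is added to the roots of $B$. Apply Lemma \ref{repair}. For large $K$, the resulting tight pieces are proper. Put $B'=B\setminus X$. By (ii), the pieces $X$ and the intersections of the parts with $B'$ are wqo.

Declare a part exceptional also if it is the only part containing some root of $B'$. Do the same if it is the first or last cell of a side to have a given root of $B'$ on its strands or on the side. This gives boundedly many exceptional parts, in terms of $K$.

In any other part, the tree and each strand segment lie wholly inside or wholly outside $B'$. Along an interval of a side between exceptional parts, the same strands lie in $B'$, and the trees are all inside or all outside. Parts whose trees are outside meet the rest of $B'$ only in roots and strands. They form boundedly many chains, which are wqo by Lemma \ref{glue}. The remaining parts form a painting, once we remove a small disc beside each root node not yet on a corner.
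\end{proof}

\subsection{Width}

In a painting, nets avoid the interiors of cells. A \emph{puncture} is a cuff made by removing a small disc that meets no cell. In this subsection the surface has at least three punctures.

A \emph{neighbourhood} of a corner that is a whole cuff is a collar. For any other corner, it is a disc meeting the boundary in one arc, which contains that corner and meets no other corner. A net is \emph{essential} if it lies in no neighbourhood of a corner. The \emph{width} is the least length of an essential net.

An inessential net has a main complementary component, which contains everything outside such a neighbourhood. If the net has length at most $\ell$, the complement of that component is an \emph{$\ell$-tile}. Two objects are \emph{$\ell$-near} if some $\ell$-tile meets both. A corner is \emph{linked} if every curve homotopic to it, with any ends sliding along the sides, has at least as many nodes as the corner.

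Removing a cell from the surface creates a new corner. Suppose that the width is much larger than $\ell$. Suppose also that the cell is interior and not $\ell$-near the boundary, or is a border cell and not $\ell$-near a corner. Then the new width is at least $\ell-3$, since a shorter net that becomes essential would give a tile witnessing nearness. The new corner is linked unless the cell is \emph{hidden}. This means that it lies in a tile bounded by fewer nodes than the cell has, where the tile avoids the boundary for an interior cell and avoids the corners for a border cell. A hidden border cell has three nodes.

To \emph{merge} a hidden cell, take such a tile of minimum length and make its contents one cell. The new cell has at most two nodes, and by minimality it connects them. Nets can be rerouted around it at no cost. We can thus merge repeatedly until any given set of hidden cells has disappeared.

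\begin{lemma}\label{peel}
Fix a scheme, a bound on the number of roots, and $\ell$. There is $\ell'$ such that every painting of sufficiently large width has an $\ell'$-repainting, obtained by removing a collar from each cuff, whose interior cells are old and not $\ell$-near the old boundary. Every part lies in an $\ell'$-tile.
\end{lemma}
\begin{proof}
Consider a cuff. If some closed curve of length at most $\ell$ is homotopic to it, then it is a corner. In that case cut off a maximal collar bounded by such a curve, and make it an exceptional part.

Take disjoint cycles $C_1,\dots,C_{\ell+3}$ around the cuff and disjoint from it, each as close to its predecessor as possible. Large width ensures that they exist and that the collars for different cuffs are disjoint. Every cell $\ell$-near the old cuff lies strictly inside $C_{\ell+3}$.

Each node of a cycle is joined through a face to the preceding cycle or to the cuff. So each node of $C_{\ell+3}$ has a \emph{spoke}, a curve to the cuff that meets each cycle once and meets no other node except at its end. Choose the spokes so that they do not cross. They divide the collar into sectors. Add to each sector the cell carrying its edge of $C_{\ell+3}$, if that cell lies outside.

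Declare exceptional one sector, and every sector whose arc on the cuff is nontrivial and contains a root node. The other sectors become border cells along $C_{\ell+3}$. Their strands are the arcs of the inner cycles, together with the old strands and the old boundary path where these are present. Shift so that these paths and the new boundary paths are null. Let $Y$ consist of the boundary nodes of the exceptional parts. The cycles and the old boundary path join the nodes on the two spokes of a sector to $Y$, as required.
\end{proof}

We may merge hidden cells before applying this lemma. The nodes of a merged cell outside the collars are joined to $Y$ by disjoint paths, since otherwise a shorter tile would contain it. So the result is still a repainting of the original painting.

\section{Switches}\label{sec:switch}

Consider a painting of large width with three punctures. Let $\Lambda$ be the block of its skeleton that lies in no $1$-tile. Away from the boundary, the faces of $\Lambda$ are discs bounded by cycles. A \emph{switch} is a connected subgraph of $\Lambda$ that lies in a disc, together with everything its cycles enclose. By (P3), its group is a subgroup of $N$. Disjoint switches are \emph{$w$-spread} if the width is at least $w$ when they are cut out of the surface. We use two operations on a spread family.

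\emph{Enlarging.} Given $\ell$, replace a switch by the disc bounded by the outer cycle constructed around it in Lemma \ref{peel}. This disc contains everything $\ell$-near the old switch, and every curve surrounding it has length greater than $\ell$. A net that meets the new switch can be extended along spokes. Hence the new family is as spread as we wish, provided the old one was sufficiently spread.

\emph{Joining.} Suppose that two switches in a $w$-spread family are joined by sufficiently many disjoint paths avoiding the other switches. Then $2w+1$ of the paths are parallel. Replace the two switches by their union with the middle path. The family remains $w$-spread, because a net of length less than $w$ that meets the middle path cannot leave the strip. By Menger's theorem, any two switches in a sufficiently spread family can be joined after enlarging.

\begin{lemma}\label{switch}
Consider a sequence of paintings of one scheme with widths tending to infinity. Suppose that for all $n$ and $w$, almost all of them have $n$ switches that are $w$-spread. Then one of the following holds.
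\begin{enumerate}
\item[(a)] For all $n$ and $w$, infinitely many of them have $n$ switches that are $w$-spread and have group $N$.
\item[(b)] There are $\ell$ and a proper subgroup $N'$ of $N$, with normalizer $\Gamma'$ in $\Gamma_0$, such that infinitely many of them have the following property. For some set of at most $\ell$ points, the part of $\Lambda$ not $\ell$-near these points or the boundary can be shifted so that its labels are in $\Gamma'$ and its faces have weights in $N'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\nu$ be largest such that (a) holds with ``group of order at least $\nu$'' in place of ``group $N$''. Assume $\nu<|N|$, and call a switch \emph{big} if its group has order greater than $\nu$. There are $n$ and $w$ such that, after discarding finitely many terms,
\begin{equation}\label{nobig}
\text{no term has $n$ big switches that are $w$-spread.}
\end{equation}
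Choose $b$ large in terms of $n$ and $w$, put $M=2nb$, and choose $L$ much larger than $M$.

Take a term with $2n^2$ extremely spread switches whose groups have order at least $\nu$. Enlarge them with parameter $L$, join them in sets of $2n$, and enlarge the results with a parameter much larger than $L$. By \eqref{nobig}, one result has a group $N'$ of order $\nu$. Shift so that its labels are in $N'$. Its constituents $S_1,\dots,S_{2n}$ then all have group $N'$.

Treat these constituents as holes in the surface, and forget the other switches. The \emph{distance} between two points is the least number of $M$-tiles in a chain joining them, where each $S_a$ counts as one point. For a connected set $X$, let $F(X)$ be the union of the boundaries of the faces of $\Lambda$ within distance $100$ of $X$. This is a connected graph. Let $X_0$ consist of the faces $L$-near the joined switch, taken before its last enlargement.

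Call a connected graph containing $F(X_0)$ \emph{consistent} if it can be shifted outside $F(X_0)$ so that its labels are in $\Gamma'$, and every face of $\Lambda$ whose boundary it contains has weight in $N'$. The graph $F(X_0)$ is consistent. Let $X\supseteq X_0$ be a maximal connected union of closed faces, none $L$-near the original boundary, such that $F=F(X)$ is consistent. A face is \emph{blocked} if it touches $X$, is not in $X$, and is not $L$-near the original boundary.

Suppose that there are no $n$ blocked faces that are pairwise not $L$-near. Then the blocked faces lie in collars and fewer than $n$ discs of bounded radius. After combining those that are close, we may take these regions disjoint. Their complement is connected and meets some $S_a$, because the $S_a$ are spread. So the complement lies in $X$, and the term has the property in (b).

It remains to exclude $n$ blocked faces that are pairwise not $L$-near. For each such face $y$, extend $F$ within $F(y)$, one edge at a time, keeping it connected and consistent. We reach an edge $e_y$ that cannot be added. Both its ends are already present. Either its label is outside $\Gamma'$, or it completes a face with weight outside $N'$. The extensions are far apart, so their union $F'$ is consistent.

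From each end of $e_y$, take a path in $F'$ towards $X$, within bounded distance of $y$, and stop it on first reaching distance $30$ from $X$. Call these paths $T_1,T_2$. Let $Q_i$ consist of the part of $T_i$ after its last point at distance $60$ from $X$, and a shortest chain of tiles from its end to $X$. We now define one or two \emph{sources} for $y$.
\begin{itemize}
\item If $e_y$ completes a face, add the rest of that face's boundary to $T_1\cup T_2$ and use the result as one source.
\item If $T_1$ and $T_2$ meet, use their union as one source. If $T_{3-i}$ comes within distance $5$ of $Q_i$, first connect them by a nearby path of $F$ and do the same.
\item Otherwise use $T_1$ and $T_2$ as two sources.
\end{itemize}
Each source is connected in $F'$ and has distance greater than $10$ from $X$. The sources for $y$, together with $e_y$, form a switch. By the choice of $L$, these switches and the $S_a$ are $w$-spread.

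We claim that for every set $Z$ of fewer than $M$ nodes, each source is joined to each $S_a$ in $F'-Z$, avoiding the other sources and the other $S_{a'}$. Delete $Z$ and all the $S_{a'}$ from $\Lambda$, and let $\Lambda'$ be the main component. Away from the original boundary, each face of $\Lambda'$ is a disc containing at most one $S_{a'}$. It has connected boundary and diameter at most $5$.

Let the source contain $T_i$. The faces of $\Lambda'$ that meet the connected set $Q_i\cup X$ have boundaries with connected union. This union lies within distance $5$ of $Q_i\cup X$, so it lies in $F$ and avoids the other sources. It meets $T_i$, since $T_i\cap Q_i$ is too long to lie in one face. It contains a neighbour of $S_a-Z$, since no short curve surrounds $S_a$. This proves the claim.

Use as many of the $S_a$ as there are sources. By the claim and Menger's theorem, $F'$ has disjoint paths from the sources to these switches, with $b$ paths at each source and each switch. By Hall's theorem, we can match sources to switches so that each pair is joined by at least $b/(2n)^2$ paths. Join along these paths. We obtain $n$ switches that are $w$-spread.

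Each is big. If $y$ has one source, then the new group contains $N'$ and an element outside $N'$. If $y$ has two, it contains $N'$ and $gN'g^{-1}$ for some $g\notin\Gamma'$. This contradicts \eqref{nobig}.
\end{proof}

\section{Proof of Theorem \ref{surface}}\label{sec:surf}

Suppose that the theorem fails for a scheme of minimum rank. We may assume that every component of every skeleton in a bad sequence contains a root. Indeed, if the rootless components are wqo, we remove them by Lemma \ref{glue}. Otherwise we take a bad sequence of these components and make one node of each a root on a corner.

Condition $(*)$ holds. By Lemma \ref{cut}, either $C$ has smaller rank, or both $B$ and $C$ contain one interval of each side. In the latter case, the paths from $\partial C$ to $\partial B$ and the strands show that a variant of $C$ is a minor of $B$. Apply Lemma \ref{bad}. By Lemma \ref{cut} and minimality, we may take all the $A_i$ to be paintings of our scheme.

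For each $K$ we have a sequence of pairs $B\subseteq A$. By Theorem \ref{grid}, the tangle of $B$ gives a wall in a disc of $\Sigma$, whose size tends to infinity with $K$. Make three punctures deep inside this wall and far apart in it. Width and tiles refer to the punctured surface. For fixed $\ell$ and large $K$, every $\ell$-tile misses most of the wall, and so is small.

Consider the following \emph{defects} of a pair. There are countably many, indexed by $\ell$ and the other data shown.
\begin{enumerate}
\item[(D0)] The width is less than $\ell$.
\item[(D1)] $A$ has an $\ell$-repainting with small parts and with a smaller group in place of $N$.
\item[(D2)] For a given $\omega\in J_m$, $A$ has an $\ell$-repainting with small parts and inherited $\varphi$, in which every interior cell with at least $m$ nodes is old and has no reading above $\omega$.
\item[(D3)] For a given side $s$ and finite set $\Omega\subseteq W^s$, there are at most $\ell$ tiles of length at most $\ell$, each meeting $s$, with the following property. For each interval of $s$ outside them there is $\omega\in\Omega$ such that all its cells with readings above $\omega$ are hidden.
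\end{enumerate}

\begin{claim}\label{defects}
For each defect and all sufficiently large $K$, only finitely many pairs in the sequence for $K$ have that defect.
\end{claim}
\begin{proof}
Suppose that infinitely many do. We show that their pieces $B$ are wqo, a contradiction. For (D1) and (D2), Lemma \ref{restrict} reduces them to paintings of smaller rank.

For (D0), cut along a minimal short essential net. The three punctures lie in one component $\Sigma_1$. With the punctures filled, $\Sigma_1$ has smaller rank than $\Sigma$. Otherwise its complement would be a disc containing no whole side or a collar of a corner, and the net would be inessential. The cells of $B$ outside $\Sigma_1$ form a small piece. Let $X\subseteq B$ contain them, have minimum order, and be inclusion-minimal subject to that. Then $X$ is a proper tight piece, and each of its components has a cell outside $\Sigma_1$. Hence $B\setminus X$ is open in the painting on $\Sigma_1$, and Lemma \ref{cut} applies.

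For (D3), merge the hidden cells in each interval and make the given tiles exceptional. This is a repainting, since the boundary path joins the two nodes of a merged cell to the ends of the side. In an interval where $\omega$ has three nodes, $o(W_3^s)$ drops. Where it has two nodes, nothing is merged and $o(W_2^s)$ drops.

Now follow the proof of Lemma \ref{restrict}. Since $B$ is open, and by the last assertion of Lemma \ref{repair}, each new root node is joined to $s$ or to a corner outside the remaining cells. So we can cut as in Lemma \ref{cut} instead of creating new cuffs. Each resulting surface is topologically simpler, or has $s$ replaced by smaller sides and no other side repeated. Its rank is smaller in either case.
\end{proof}

By Claim \ref{defects}, we can choose pairs diagonally, with $K\to\infty$ and with the $A$'s forming a subsequence of our bad sequence, so that each defect occurs only finitely often. Rename these terms $A_1,A_2,\dots$. Their widths tend to infinity. By \eqref{linked}, we may assume that their corners are linked. Passing to a subsequence, we may also assume that they have the same root points, listed in the same order, and the same values of $\varphi$ on paths between these points and the base point. There are only finitely many possibilities, because this groupoid is finitely generated. Put $H=A_1$.

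\begin{claim}\label{plenty}
For all $n$ and $w$, some $A_j$ with $j>1$ has $n$ switches with group $N$ and distinct cells $c'$, one for each cell $c$ of $H$, such that:
\begin{itemize}
\item a reading of $c$ is a minor of a reading of $c'$;
\item interior cells correspond to interior cells, and border cells correspond to cells on the same side in the same order;
\item removing the cells $c'$ and the switches leaves width at least $w$, and the corners made by the cells $c'$ are linked.
\end{itemize}
\end{claim}
\begin{proof}
Fix a reading $\omega_c$ of each cell of $H$. We choose the cells $c'$ one at a time and remove them from the surface. We use thresholds $\ell_1\gg\ell_2\gg\dots\gg w$, one for each step.

Start with the interior cells. At step $i$, choose a cell with a reading above $\omega_c$ that is neither hidden nor $\ell_i$-near the current boundary. If there is none, merge the hidden candidates and apply Lemma \ref{peel}. This gives a fixed defect (D2).

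Next treat each side in order. Choose the first cell after the previous choice that has a reading above $\omega_c$ and is neither hidden nor $\ell_i$-near a corner. At each step, the candidates near the two corners of the current side are covered by two tiles of bounded length. So a failure gives a fixed defect (D3). The selection therefore succeeds for all large $j$.

The walls supply arbitrarily many spread switches, so Lemma \ref{switch} applies. Suppose that (b) holds. Pass to a subsequence, and keep a maximal subset of the given points whose puncturing leaves the width tending to infinity. The other points are boundedly near these or the boundary. Merge the cells hidden behind single nodes and apply Lemma \ref{peel}. The remaining skeleton has labels in $\Gamma'$, and its faces are discs with weights in $N'$. It therefore satisfies (P3) for $N'\trianglelefteq\Gamma'$, giving (D1) infinitely often.

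Thus (a) holds. Take a very spread family with more switches than needed. Each $c'$ is near at most one of them, and we discard those switches.
\end{proof}

We now show that $H\le A_j$ if $n$ and $w$ are large enough.

Enlarge each switch to the part of $\Lambda$ inside a cycle, which is $2$-connected. Since $\Lambda$ is $2$-connected, two disjoint paths lead from the switch to distant nodes. Call their first nodes the \emph{ends} of the switch. The ratios of the weights of paths between the ends generate $N$. To see this, add a two-edge path between the ends, with the weight of one existing path, and apply Lemma \ref{ears}. Consequently a route through $|N|$ switches in series can be given any weight in its coset of $N$. Indeed, each further switch strictly enlarges the set of available weights until that set is a whole coset.

The \emph{terminals} are the root nodes, the nodes of the cells $c'$, and the ends of the switches. Suppose that a node $x$ of $c'$ corresponds to a node $v$ of $c$, and that the two readings shift them by $g'$ and $g$ respectively. Put $\sigma(x)=g^{-1}g'$. Put $\sigma=1$ at the root nodes. With these shifts, $c'$ contains $c$ as a rooted minor.

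Shrink the discs of the cells of $H$ so that they are disjoint. Each node becomes a star joining its copies in these discs, and also its root point if it has one. Place $|N|$ further small discs on each leg that ends at a cell. By an isotopy fixing the corners, move each cell $c$ onto $c'$ and the further discs onto switches. Border cells slide along their sides. An interior cell moves along $\beta^{-1}\beta'$, where the two readings are along $\beta$ and $\beta'$; this matches the nodes in the required order. By the definition of readings, a path of a moved star between leaves $x$ and $y$ has $\varphi$-value
\begin{equation}\label{coset}
\sigma(x)^{-1}\sigma(y)N .
\end{equation}
Let $\Sigma^*$ be the surface with all these discs removed, and let $F$ be the forest left by the stars. The pair $(\Sigma^*,F)$ depends, up to homeomorphism, only on $H$.

Theorem \ref{route} produces a forest only up to a homeomorphism, which could change its $\varphi$-values. We correct for this as follows. The homeomorphisms of $\Sigma^*$ fixing its boundary act on the finite set of homomorphisms from the groupoid of paths between terminals to $\Gamma_0/N$. Let $h_1,\dots,h_p$ represent the cosets of the kernel of this action. Let $U$ be the graph $h_1(F)\cup\dots\cup h_p(F)$, drawn in general position. Remove a disc from each edge of $U$ and match these discs with further switches. This fixes $n$, and what remains of $U$ is a forest.

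Apply Theorem \ref{route} to this forest and the skeleton outside the chosen cells and switches. Beforehand, delete the nodes of the switches other than their ends, and add a thin strip behind the sides so that only terminals lie on the boundary. Large width gives the first hypothesis. For the second, a short curve around a cuff with sides must visit every side. It thus contains disjoint curves across the corners, each of which is linked.

Restoring paths through the further switches gives a model of $h(U)$, up to homotopy, for some homeomorphism $h$ of $\Sigma^*$. Choose $h_i$ with $hh_i$ in the kernel. The model contains a forest homotopic to $hh_i(F)$. This forest has the same connections and the same $\varphi$-values as $F$.

Shift the central tree of each star to be null, compatibly with \eqref{coset} and with shift $1$ at its root if it has one. Each leg has the required weight modulo $N$. Choose the paths through its switches to make the weight exact. We obtain disjoint null trees joining the copies of each node, with shifts $\sigma$ at their leaves. The strands join the tuples of consecutive chosen border cells by null paths, disjoint from these trees. Together with the models inside the cells $c'$, this shows that $H\le A_j$, a contradiction. \qed

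\section{Proof of Theorem \ref{plain}: large $K_t$-model}\label{sec:clique}

A \emph{$\Delta$-complete model} is a family of disjoint trees that can be shifted to be null so that, between any two trees, there is an edge with each label in $\Delta$. The next lemma is essentially due to Geelen and Gerards \cite{GG} when $\Delta$ is abelian. Its rerouting step follows \cite{TY}, and the use of Theorem \ref{pap} follows \cite{MMW}.

\begin{lemma}\label{clique}
For every $n$ there is $t$ such that a $\Delta$-labelled graph $G$ with a $K_t$-model $\mu$ has one of the following:
\begin{enumerate}
\item[(a)] a $\Delta$-complete model with $n$ trees, each containing a branch set of $\mu$;
\item[(b)] a set $Y$ and a block of $G-Y$ that meets more than $|Y|+1$ branch sets of $\mu$ and whose group is a proper subgroup of $\Delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Make the branch sets null. By the bipartite Ramsey theorem and a further shifting, there are many branch sets $T_i,T_i'$ with all model edges from $T_i$ to $T_j'$ null. Let $U_i$ be the tree formed by $T_i$, $T_i'$, and the edge between them, and let its \emph{centre} be an end of that edge. A centre has null paths to any two other trees $U_j,U_l$ that are disjoint except at the centre. We call such a pair a \emph{fan}.

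We maintain a subgroup $\Delta'$, initially trivial, and many \emph{handles} for each of its generators. A handle is a path of that weight between two of the trees, internally disjoint from all of them. Handles are disjoint, each tree contains at most one handle end, and many trees contain none. There will be fewer than $|\Delta|$ rounds, so the required numbers can be chosen backwards.

Suppose that $\Delta'\ne\Delta$, and apply Theorem \ref{pap} to the centres with a large $r$. If a small set $Y$ meets all paths with weights outside $\Delta'$, then the centres of the trees avoiding $Y$ lie in one block of $G-Y$. By Lemma \ref{ears}, its group lies in $\Delta'$, and (b) holds.

Otherwise there are $r$ disjoint such paths, with no internal centres. Attach the interior of each handle to one of its trees, and choose the paths to have the fewest edges outside these extended trees. If they meet a tree that contains none of their ends, follow that tree from its centre to the first vertex on a path. No path is reached in this way three times. Indeed, the middle connection would split it into two paths between centres, one of which has weight outside $\Delta'$ and fewer edges outside the trees. So at most $4r$ extended trees are met. Discard these trees and their handles.

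Join the ends of the $r$ paths by disjoint fans to distinct surviving trees without handles. In the union of the paths and fans, apply Theorem \ref{pap} to the tips of the fans. A set of fewer than $r/2$ vertices misses some path and both its fans. After the tips are identified, this path and its fans form a $2$-connected graph whose group is not contained in $\Delta'$. By Lemma \ref{ears}, such a set cannot meet all paths between tips with weights outside $\Delta'$. Hence there are at least $r/4$ disjoint ones. Many have the same weight, and they are handles for a new generator.

Once $\Delta'=\Delta$, each element is a product of fewer than $|\Delta|$ generators. Using disjoint sets of handles, join each two of $n$ unused trees by paths of all weights in $\Delta$. This gives (a).
\end{proof}

A vertex set $T$ is \emph{free} for a model if no separation of order less than $|T|$ has $T$ on one side and a tree of the model strictly on the other.

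\begin{lemma}\label{rooted}
For every rooted $\Delta$-labelled graph $H$ there is $n$ such that the following holds. Suppose that $G$ is $\Delta$-labelled, has as many roots as $H$, and has a $\Delta$-complete model with $n$ trees. If the roots of $G$ are distinct and form a free set, then $H\le G$.
\end{lemma}
\begin{proof}
Let $T$ be the set of roots and let $m=|T|$. Choose a centre in each tree. Repeat the following $m$ times. Link $T$ to centres of undiscarded trees by $m$ disjoint paths with the fewest edges outside those trees. Freeness guarantees such paths. They meet no undiscarded tree except the $m$ trees where they end, since otherwise one path could be diverted. Discard these $m$ trees.

Join the $m^2$ centres used, through their own trees, to distinct surviving trees. A set of fewer than $m$ vertices misses all the extensions for one of the linkages, and misses a path in that linkage. By Menger's theorem, there are $m$ disjoint paths from $T$ to distinct surviving trees that meet the surviving trees only at their ends. Assign a further tree to each vertex and each edge of $H$. Edges with all labels are available between these trees, so we can complete the model.
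\end{proof}

\section{Proof of Theorem \ref{plain}: near-embeddings}\label{sec:near}

\begin{lemma}\label{near}
For every $\alpha$ and every bound on the number of apices, there is $\ell$ such that the following holds. Suppose that the skeleton of a plain assembly satisfies outcome (2) of Theorem \ref{structure} with a sufficiently large flat wall. Then the assembly has an $\ell$-repainting in which each part misses most of that wall.
\end{lemma}
\begin{proof}
Make the deleted vertices apices and put them in $Y$. Assign each one-node cell of the assembly to a cell or vortex containing its node. Everything attached only to apices forms an exceptional part. From now on, cells and nodes are those of the near-embedding. By splitting cells, we may assume that each has a tree whose leaves are its nodes. This gives a skeleton drawn in the surface. Take $\Gamma_0=N=\Gamma$, and make three punctures deep in the wall.

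We first repeat two simplifications. Suppose that a cell lies in a connected set of cells with fewer boundary nodes, which has no inner node in a vortex and misses most of the wall. Replace such a set of minimum order by one cell, drawn along a path between its nodes.

Next, suppose that a net, short in terms of $\alpha$, is essential or surrounds a vortex. Add to the apices its nodes and the adhesion sets of the vortices where it meets them. Cut along it and keep the component containing the wall. The pieces of vortices on each new cuff concatenate to a vortex of the same adhesion. This lowers the genus or the number of vortices, so it happens boundedly often.

\emph{Linking a vortex.} Fix a vortex and put $q=\alpha+1$. Let $O$ be a simple closed curve homotopic to its cuff and meeting the skeleton only in nodes. Let $V_O$ consist of the vortex and the skeleton between the cuff and $O$. A \emph{ring} on $O$ is a cyclic sequence $V_1,S_1,\dots,V_m,S_m$ such that:
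\begin{itemize}
\item the $V_i$ are edge-disjoint graphs with union $V_O$;
\item $S_i\subseteq V(V_i)\cap V(V_{i+1})$ and $|S_i|\le q$;
\item each vertex occurs in an interval of the cyclic sequence;
\item the nodes of $O$ lie, in their cyclic order, in distinct sets $S_i$.
\end{itemize}
The cuff itself has a ring.

Two sets $S_i$ separate any arc of $O$ from the complementary arc, so $V_O$ has no $2q+1$ disjoint paths between these arcs. It follows that $O$ has no node outside the first $4q+2$ cycles around the cuff, chosen as in Lemma \ref{peel}. Otherwise either $2q+1$ of these cycles cross $O$ and give nested paths around that node, or $2q+1$ lie in $V_O$. In the second case they give the forbidden paths together with $4q+2$ disjoint paths leaving the cuff.

Choose a ring with $V_O$ having as many edges as possible, and then as many vertices as possible. We claim that each $V_i$ has $q$ disjoint paths from $S_{i-1}$ to $S_i$. If not, Menger's theorem lets us refine the ring so that some $S_i$ has fewer than $q$ vertices. Consider the face just outside $O$ at the corresponding position. If it has a node not on $O$, push $O$ out to that node and add the node to a new copy of $S_i$. Otherwise it has an edge with both ends on $O$. This edge and an arc of $O$ bound a disc. Absorb the disc, and unite it with the $V_j$ along that arc. Both operations contradict maximality.

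\emph{Forming the sides.} Take three more cycles outside $O$, with spokes ending on $O$, as in Lemma \ref{peel}. Continue each spoke by the set $S_i$ at its end. We obtain sectors separated by sets of $q+3$ vertices, each crossed by $q+3$ disjoint paths, one of them on the outer cycle.

Add one of these sets $S_i$ to the apices. Make exceptional the sectors beside it, and those in which one of its vertices first or last appears. The other sectors form boundedly many intervals with disjoint strands. The nodes of a cell inside the outer cycle form a clique, so they lie together in some sector, and we assign the cell to that sector. A strand meets each separating set once, so a cell used by a strand is assigned to the sector where it is used. Cells carrying edges of the outer cycle are treated as in Lemma \ref{peel}.

Let $Y$ also contain all new apices, the boundary vertices of the exceptional parts, and three distant nodes of the wall. The strands and the outer cycle join the boundary of each sector to $Y$. Finally, consider a cell outside the outer cycles. If fewer nodes than it has separated it from $Y$, the separated part could contain neither most of the wall nor one of the three cycles around a vortex. It would therefore avoid the vortices, and would have been merged in the first step. So we have a repainting.
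\end{proof}

\section{Proof of Theorem \ref{plain}}\label{sec:end}

Suppose that the theorem fails, with $(|\Delta|,o(J))$ lexicographically least. As in section \ref{sec:surf}, we may assume that every component of every skeleton contains a root. Condition $(*)$ holds by contracting the paths from $\partial C$ to $\partial B$. Apply Lemma \ref{bad}, pass to a subsequence in which the roots have the same pattern, and put $H=A_1$.

Let $H^+$ be the skeleton of $H$, rooted at its root nodes and, once for each one-node cell, at the node of that cell. Choose $n$ as in Lemma \ref{rooted} for $H^+$, and more than three times its number of roots. Choose $t$ by Lemma \ref{clique}, then $\alpha$ by Theorem \ref{structure}, and finally $K$ sufficiently large. Consider the pairs $B\subseteq A$ for this $K$ with $A\ne A_1$. Apply Theorems \ref{grid} and \ref{structure} to the tangle of $B$, and then Lemma \ref{clique} if there is a $K_t$-model. One of the following cases occurs infinitely often. In each case we show that the corresponding pieces $B$ include an infinite wqo family, which is a contradiction.

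\emph{Case 1: there is a near-embedding.} Lemma \ref{near} gives a repainting with small parts and a bound independent of $K$. By Lemma \ref{restrict} and Theorem \ref{surface}, the pieces $B$ are wqo.

\emph{Case 2: Lemma \ref{clique}(b) holds.} Shift the block so that its labels lie in a proper subgroup $\Delta'$. For each vertex $v$ of the block, form a piece from everything outside the block that is attached only to $v$, $Y$, and the apices. Put the cells not attached to the block into one further piece. These pieces are small. They are tight when $Y$ and one vertex of the block are added to the roots.

By Lemma \ref{repair}, after a proper tight piece $X$ is removed, what remains of these pieces is wqo. Set aside the further piece and the boundedly many pieces that contain a root of $B\setminus X$ outside the block, $Y$, and the apices. The rest is a $(\Delta',J')$-plain assembly for a wqo set $J'$, with $Y$ added to the apices. By the minimality of $|\Delta|$, the pieces $B$ are wqo.

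\emph{Case 3: there is a $\Delta$-complete model with $n$ trees.} By \eqref{linked}, the set $T$ of root nodes of $A$ is free. For each one-node cell $\omega$ of $H$ in turn, look for a cell of $A$ that lies above $\omega$ after a shift by an element of $\Delta$. We require its node to be new and $T$ to remain free when that node is added. If this always succeeds, apply these shifts. Lemma \ref{rooted} then gives a model of $H^+$, and adding the chosen cells gives $H\le A$, which is impossible.

So the process fails at some $\omega$, which we may take to be the same for infinitely many pairs. The node of every candidate cell lies on the $T$-side of a separation of order $|T|$ between $T$ and a tree of the model. Since $T$ is free, submodularity shows that one such separation has all these nodes on its $T$-side. Hence the candidates in $B$ lie in a small piece, and so in a proper tight piece $X$.

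Now $B\setminus X$ is $(\Delta,J')$-plain, where $J'$ consists of the members of $J$ with no $\Delta$-shift above $\omega$. Since $o(J')<o(J)$, the pieces $B\setminus X$ are wqo. The pieces $X$ are wqo by Lemma \ref{bad}(ii), and hence so are the pieces $B$.

This completes the proof of Theorem \ref{plain}, and with it that of Theorem \ref{main}. \qed

\end{document}
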